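\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{sample}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\Rom}{\RR_{\mathrm{om}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\st}{\operatorname{st}}

\title{O-minimal flows along the integers and the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a bounded sequence obtained by composing functions definable in an o-minimal structure with finitely many integer parts of polynomial size. We prove that the M\"obius function is orthogonal to every such sequence, with a power saving that is uniform in all real parameters. The proof shows that the only possible sources of correlation are arithmetic progressions and the characters $n^{i\tau}$. These are excluded by the recently established zero-free half-plane for Dirichlet $L$-functions. We deduce a formula for the sum of any such sequence over the primes. We also prove an equidistribution criterion for definable flows on nilmanifolds, sampled at the integers or at the primes.
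\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix an o-minimal expansion $\Rom$ of the real field. Let $G$ be a real unipotent group, that is, a real algebraic group of upper triangular matrices with unit diagonal, and let $\Gamma$ be a lattice in $G$. Peterzil and Starchenko \cite{PS} determined the closure of the image in $G/\Gamma$ of any definable subset of $G$. For polynomially bounded $\Rom$ they also showed that a dense definable curve is equidistributed (see \cite{BSX} for other homogeneous spaces). These results concern continuous time. A point of $G$ is brought into a fundamental domain by taking finitely many nested integer parts, so the arithmetic form of their question is the following.

\medskip
\emph{A sequence is built from definable functions and the integer part, composed in any order. How is it distributed along the integers, and along the primes?}
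\medskip

Two cases have been studied in depth. When the definable functions are polynomials, the distribution along the integers was found by Leibman \cite{Le} and by Bergelson and Leibman \cite{BL}. Green and Tao \cite{GT1,GT2} made the theory quantitative and proved that nilsequences are orthogonal to the M\"obius function. When functions from a Hardy field are applied directly to $n$, there are the theorems of Boshernitzan \cite{Bo}, Frantzikinakis \cite{Fr}, Richter \cite{Ri} and Tsinas \cite{Ts} along the integers, and those of \cite{BKS,KT} along the primes.

Neither case includes a sequence like $n^{\pi}\sqrt{\{\sqrt2\,n^2\}}$, in which a fractional part is fed into a non-polynomial function and then magnified by a power of $n$. For nested semialgebraic functions, the question of distribution along the integers was raised by Raffer \cite{Ra} in connection with models of arithmetic. Here we allow every o-minimal structure, any depth of nesting and arbitrary real parameters.

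We need some notation to state the main result.

\begin{defn}
A \emph{scheme} consists of definable functions $f_i:\RR^s\times\RR^i\to\RR$, $i=1,\dots,k$, and a definable $F:\RR^s\times\RR^{k+1}\to\CC$ with $|F|\le1$. For a parameter $a\in\RR^s$ and a positive integer $n$ put
\[
m_0=n,\qquad m_i=\lfloor f_i(a;m_0,\dots,m_{i-1})\rfloor,\qquad F_a[n]=F(a;m_0,\dots,m_k),
\]
and write $m(n)=(m_0,\dots,m_k)$. The parameter $a$ is \emph{$(A,N)$-admissible} if $|m_i|\le N^A$ for all $i$ and all $n\le N$.
\end{defn}

Let $\mu$ and $\Lambda$ be the M\"obius and von Mangoldt functions.

\begin{thm}\label{main}
For every scheme and every $A$ there are $c,C>0$ such that, for all $N$ and all $(A,N)$-admissible $a$,
\[
\Bigl|\sum_{n\le N}\mu(n)F_a[n]\Bigr|\le CN^{1-c}.
\]
\end{thm}

In particular, $\mu$ is orthogonal to every definable flow on a nilmanifold.

\begin{cor}\label{cor-nil}
Fix a scheme, a number $A$, a definable $g:\RR^s\times\RR^{k+1}\to G$ and a Lipschitz function $\Phi$ on $G/\Gamma$. There is $c>0$ such that
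\[
\sum_{n\le N}\mu(n)\,\Phi\bigl(g(a;m(n))\Gamma\bigr)=O(N^{1-c}),
\]
uniformly over the $(A,N)$-admissible $a$ for which the entries of $g(a;m(n))$, $n\le N$, are bounded by $N^A$.
\end{cor}

The behaviour of a sequence on the primes is then determined by its behaviour on the multiples of very small numbers.

\begin{cor}\label{cor-primes}
For every scheme, every $A$ and every $0<\eta<1$ there is $c>0$ such that, uniformly over $(A,N)$-admissible $a$,
\[
\sum_{n\le N}\Lambda(n)F_a[n]=-\sum_{d\le N^\eta}\mu(d)\log d\sum_{n\le N,\ d\mid n}F_a[n]+O(N^{1-c}).
\]
The same holds for the sequences in Corollary~\ref{cor-nil}.
\end{cor}

Theorem~\ref{main} is deduced from the zero-free half-plane of \cite{OAI} (Fact~\ref{qrh} below) and from the following inverse theorem. Its proof uses no information on zeros and takes up most of the paper.

\begin{thm}\label{inverse}
For every scheme, every $A$ and every $\ep>0$ there are $c,A'>0$ with the following property. Suppose that $N$ is sufficiently large, $a$ is $(A,N)$-admissible and $|\sum_{n\le N}\mu(n)F_a[n]|\ge N^{1-c}$. Then there are an arithmetic progression $P\subseteq\{1,\dots,N\}$ and a real $\tau$, $|\tau|\le N^{A'}$, such that
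\[
\Bigl|\sum_{n\in P}\mu(n)n^{i\tau}\Bigr|\ge N^{1-\ep}.
\]
\end{thm}

In the last section we prove a discrete counterpart of the equidistribution theorem of \cite{PS} (Theorem~\ref{equi}). If the $f_i$ and the image of $g$ in $G/[G,G]$ stay quantitatively away from rational polynomials, then $g(m(n))\Gamma$ is equidistributed with a power saving, both along the integers and along the primes. For example, $p^{\pi}\sqrt{\{\sqrt2\,p^2\}}$ is uniformly distributed modulo $1$ as $p$ runs over the primes.

\begin{rem}
\begin{enumerate}
\item Theorem~\ref{main} applies to every bounded function of $n$ that is computed in a fixed number of steps, on reals of polynomial size, by arithmetic operations, comparisons, integer parts, $\exp$, $\log$ and $\sin$. No Diophantine condition is placed on the constants, and they may depend on $N$.
\item Some bound on the $m_i$ is necessary. By the Chinese remainder theorem, every sequence of $N$ zeros and ones has the form $a \bmod (1+nb)$ for suitable large integers $a,b$.
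\item A zero-free half-plane is also necessary, at least for $\zeta$, as the case $F=1$ shows. The progression and the factor $n^{i\tau}$ in Theorem~\ref{inverse} are themselves given by a scheme in $\RR_{\mathrm{an},\exp}$.
\item Our exponents are not effective. The hypothesis of Theorem~\ref{equi} is quantitative, so that theorem does not contain the qualitative results of \cite{Le,BL} for Liouville coefficients.
\end{enumerate}
\end{rem}

\subsection{On the proof}
The points $m(n)$ are the integer points of a very thin definable region, which we call a tower. The argument has three parts.

First we prove a Weyl criterion on towers (Theorem~\ref{weyl}). Taylor expansion is useless on intervals, because the fractional parts move. We expand instead along polynomial arcs of integer points on which all fractional parts are almost constant. Freezing a polynomial phase on short progressions is a familiar device, see for example \cite{GT3}. The difficulty is to do this while other prescribed sequences remain equidistributed. We achieve it with random quadratic arcs, whose points turn out to be pairwise almost independent (Section~\ref{sec-arcs}).

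Next we simplify an arbitrary tower until every step is either a pure logarithm $t\log n$, or is far from every sum of a logarithm and a rational polynomial (Section~\ref{sec-normal}).

Finally we prove a bilinear estimate for phases of the second kind (Section~\ref{sec-bilinear}). Its core is an algebraic statement about the map $(u,v)\mapsto uv$ on towers.

The use of Vaughan's identity and the Cauchy--Schwarz inequality follows \cite{GT2}. The characters $n^{i\tau}$ appear as the obstruction to a bilinear estimate for nilsequences in \cite{MSTT}. Our nonstandard bookkeeping is modelled on \cite{Tao}, and bounding the derivatives of a definable function outside a small set is an idea used in \cite{PW}.

\section{Preliminaries}

\subsection{Exponential sums and nilmanifolds}
We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance from $x$ to $\ZZ$, and $[L]=\{1,\dots,L\}$. Averages are denoted by $\EE$.

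A \emph{horizontal character} is a Lie homomorphism $\chi:G\to\RR$ with $\chi(\Gamma)\subseteq\ZZ$. These form a free abelian group of finite rank, which we identify with some $\ZZ^r$. The metric on $G/\Gamma$ comes from a right-invariant metric on $G$, and integrals are taken for the invariant probability measure.

\begin{fact}[{\cite[Theorem 2.9]{GT1}}]\label{GT}
Given $G,\Gamma$ and $D$ there is $C$ such that the following holds. Let the entries of $g:\ZZ\to G$ be polynomials of degree at most $D$. Let $\Phi$ have integral $0$ and Lipschitz norm at most $1$, and suppose that $|\EE_{l\in[L]}\Phi(g(l)\Gamma)|>\delta$, where $0<\delta<1/2$. Then there is a horizontal character $\chi$, $0<|\chi|\le\delta^{-C}$, such that $\chi(g(l))=\sum_i\beta_i\binom li$ with $\|\beta_i\|\le\delta^{-C}L^{-i}$ for all $i\ge1$.
\end{fact}

For $G=\RR$ this is a form of Weyl's inequality. In particular, if $p$ has degree $s\ge1$ and leading coefficient $\alpha$, and $|\EE_{l\in[L]}e(p(l))|>\delta$, then $\|q\alpha\|\le\delta^{-C_s}L^{-s}$ for some integer $1\le q\le\delta^{-C_s}$.

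\begin{fact}[van der Corput, {\cite[Theorem 5.13]{Ti}}]\label{vdc}
Let $r\ge4$ and $K=2^{r-1}$. If $\phi$ is $C^r$ and $\lambda\le|\phi^{(r)}|\le h\lambda$ on $[0,L]$, then
\[
\EE_{l\in[L]}\,e(\phi(l))\ll h^{2/K}\lambda^{1/(2K-2)}+L^{-2/K}\lambda^{-1/(2K-2)}.
\]
\end{fact}

\begin{fact}[\cite{OAI}]\label{qrh}
No Dirichlet $L$-function has a zero with real part greater than $7/8$.
\end{fact}

Fact~\ref{qrh} is used only through two classical consequences. One is $\sum_{n\le x}\Lambda(n)=x+O_\ep(x^{7/8+\ep})$. The other is
\begin{equation}\label{mobius-major}
\sum_{n\le x,\ n\equiv b\ (q)}\mu(n)n^{i\tau}\ll_\ep x^{7/8+\ep}\bigl(q(2+|\tau|)\bigr)^\ep .
\end{equation}
To get \eqref{mobius-major}, take out the factor $\gcd(b,q)$, expand in characters modulo $q$, and apply Perron's formula with Littlewood's bound for $1/L$ in a zero-free half-plane (the argument of \cite[\S\S14.2, 14.25]{Ti}). Any half-plane would serve equally well.

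\subsection{O-minimal preliminaries}
We use cell decomposition and the monotonicity theorem \cite{vdD}. By \cite{Sp} we may enlarge $\Rom$, and we assume from now on that $\log$ and the restriction of $e(\cdot)$ to $[0,1]$ are definable. We also use the following bound, see \cite[Chapter 5]{YC}.

\begin{fact}\label{cover}
A definable subset of $[0,1]^D$ with empty interior meets $O(\rho^{1-D})$ cubes of a grid of mesh $\rho\le1$. The constant is uniform in definable families.
\end{fact}

\subsection{Orders of magnitude}
In Sections~\ref{sec-towers}--\ref{sec-bilinear} we work in an ultrapower of $\RR$ by a non-principal ultrafilter on $\mathbb N$, and $N$ is a fixed infinite integer. Numbers, functions and families are internal. \emph{Definable} means definable in the ultrapower of $\Rom$, with arbitrary parameters. Degrees, dimensions, implied constants and exponents such as $A,c,\ep,\kappa$ are standard. A number $x$ is
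\begin{itemize}
\item \emph{moderate} if $|x|\le N^A$ for some $A$;
\item \emph{mild} if $|x|\le N^\ep$ for every $\ep>0$;
\item \emph{negligible} if $|x|\le N^{-\ep}$ for some $\ep>0$;
\item \emph{large} if it is positive and moderate, but not mild.
\end{itemize}
We apply these words to functions through the supremum norm. A \emph{mild rational} is a quotient of two mild integers. Note that $x\neq0$ is non-negligible exactly when $1/x$ is mild. A sum of mildly many negligible terms is negligible; this is our pigeonhole principle.

\begin{lem}\label{overspill}
Let $(x_h)$ be indexed by a set of integer vectors. If $x_h$ is negligible for every mild $h$, then there is $c>0$ such that $|x_h|\le N^{-c}$ whenever $|h|\le N^c$.
\end{lem}

\begin{proof}
Consider the positive integers $j$ for which some $h$ with $|h|\le N^{1/j}$ has $|x_h|>N^{-1/j}$. They form an internal set with no infinite element, so this set has a standard bound.
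\end{proof}

A \emph{box} is a product of intervals of non-negligible length with standardly bounded endpoints. A function on a box is \emph{smooth} if it is $C^r$ for every standard $r$, and a single $N^A$ bounds all its derivatives of standard order, including the function itself. We put $\deg\phi=\st\log_N\sup|\phi|$, allowing the value $-\infty$.

\begin{lem}\label{interp}
If $\phi$ is smooth then $\deg\partial^\beta\phi\le\deg\phi$ for all $\beta$. In particular, a mild smooth function has mild derivatives.
\end{lem}

\begin{proof}
Every point lies in a cube of side $\sigma=N^{-\ep}$ inside the box. Compare $\phi$ with a Taylor polynomial on this cube and use Markov's inequality. For $r>|\beta|$ this gives $|\partial^\beta\phi|\ll\sigma^{-|\beta|}(\sup|\phi|+N^A\sigma^r)$. Let $r\to\infty$, and then $\ep\to0$.
\end{proof}

\section{Towers}\label{sec-towers}

\begin{defn}
Let $d\in\{1,2\}$, let $N_1,\dots,N_d$ be large, and let $B=B_0\times J_1\times\dots\times J_k$ be a box with $B_0\subseteq(0,2]^d$ and $J_i\subseteq[0,1)$. A \emph{tower} of height $k$ over $B$ is a set $R=R_k$ obtained as follows:
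\begin{align*}
R_0&=\{(N_1x_1,\dots,N_dx_d):x\in B_0\},\\
R_i&=\{(m,m_i):m\in R_{i-1},\ f_i(m)-m_i\in J_i\}.
\end{align*}
Here $f_i$, the $i$-th \emph{step}, is a moderate definable function on $R_{i-1}$. A \emph{subtower} is obtained by passing to a sub-box of $B$.
\end{defn}

The coordinates of a point of $R$ are called its \emph{variables}. The numbers $x_j$ and $y_i=f_i-m_i$ are its \emph{box coordinates}. They give a bijection $R\to B$, through which we view functions on $R$ as functions on $B$. Smoothness and Lipschitz constants always refer to the box coordinates. If $P$ is a polynomial in the variables, and $m_i$ is the only variable occurring in $P$ that depends on $y_i$, then
\begin{equation}\label{dy}
\partial_{y_i}P=-\partial P/\partial m_i .
\end{equation}

Let $R(\ZZ)$ be the set of integer points of $R$. At most one of them lies above each integer point of $R_0$. So we may regard a function on $R(\ZZ)$ as a function of the base variables, equal to zero where there is no such point. Put
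\[
\la\Psi\ra_R=\frac1{N_1\cdots N_d}\sum_{m\in R(\ZZ)}\Psi(m).
\]
A \emph{class} is a residue class of integer vectors to a mild modulus. The tower is \emph{equidistributed} if
\[
\la 1_{B'}1_{C}\ra_R-q^{-d-k}\operatorname{vol}(B')
\]
is negligible for every product of intervals $B'\subseteq B$ and every class $C$ of modulus $q$. A function $\Psi$ is \emph{uniform on $R$} if $\la\Psi1_C\ra_{R'}$ is negligible for every subtower $R'$ and every class $C$.

\begin{defn}
An \emph{integer polynomial} is a polynomial in the variables with moderate integer coefficients. A \emph{rational polynomial} is an integer polynomial divided by a nonzero mild integer.

A function $f$ is \emph{near-rational} on $R$ if $f-P$ is mild on $R$ for some rational polynomial $P$. It is \emph{irrational} on $R$ if it is not near-rational on any subtower. The tower is \emph{free} if each $f_i$ is irrational on $R_{i-1}$.
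\end{defn}

Irrationality is preserved when we add a near-rational function, multiply by a nonzero mild rational, or pass to a subtower.

\begin{lem}\label{constant}
An integer polynomial which is mild on a free tower is constant.
\end{lem}

\begin{proof}
For $k=0$ this holds because the sides of $R_0$ are large. Let $k\ge1$ and $P=\sum_{j\le r}P_jm_k^j$ with $P_r\ne0$. By induction it is enough to exclude $r\ge1$. Markov's inequality in $y_k$ shows that all derivatives $\partial^jP/\partial m_k^j$ are mild. Taking $j=r$, we see by induction that $P_r$ is a nonzero mild constant $h$. Taking $j=r-1$, we see that $rhm_k+P_{r-1}$ is mild, and hence so is $rhf_k+P_{r-1}$. This contradicts the irrationality of $f_k$.
\end{proof}

The next proposition is where o-minimality enters. We refer to its use as \emph{regularizing}.

\begin{prop}\label{regular}
Let $R$ be an equidistributed tower and $\Psi$ a mild function with $\la\Psi\ra_R$ non-negligible. Let $\phi_1,\dots,\phi_t$ be moderate definable functions on $R$, and let $\mathcal D$ be the ring generated by them and their derivatives. Then there is a subtower $R'$, with $\la\Psi\ra_{R'}$ non-negligible, such that:
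\begin{enumerate}
\item every $\phi\in\mathcal D$ is smooth on $R'$;
\item for every $\phi\in\mathcal D$, the function $\st\log_N|\phi|$ is constant on $R'$;
\item if a finite linear combination of elements of $\mathcal D$ with moderate coefficients is mild on some subtower of $R'$, then it is mild on $R'$.
\end{enumerate}
\end{prop}

\begin{proof}
An affine change of the box coordinates affects derivatives only by mild factors, so we may take $B=[0,1]^D$. Derivatives are set equal to zero where they do not exist. Thus $\mathcal D$ is a countable ring of definable functions.

Put $\delta=|\la\Psi\ra_R|$, choose a mild integer $K\ge\delta^{-1}\sup|\Psi|\,(\log N)^2$, and divide $B$ into cubes of side $K^{-2}$. Call a cube \emph{good} for a pair $(\phi,A)\in\mathcal D\times\mathbb N$ if $\phi$ is $C^1$ on it and
\begin{equation}\label{logder}
|\nabla\phi|\le K(|\phi|+N^{-A})\quad\text{at each of its points where }|\phi|\le N^A .
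\end{equation}
Any line parallel to the $i$-th axis is a union of $O(1)$ intervals and points on which $\phi$ is monotone and of constant sign. So the integral of $|\partial_i\phi|/(|\phi|+N^{-A})$ over the part of the line where $|\phi|\le N^A$ is $O(\log N)$. Hence \eqref{logder} fails only on a definable set of volume $O(K^{-1}\log N)$.

Apply Fact~\ref{cover} to the boundary of this set, and to the set where $\phi$ is not $C^1$. It follows that the bad cubes have total volume $O(K^{-1}\log N)$. By equidistribution they contribute $o(\delta)$ to $\la\Psi\ra_R$. Therefore, given finitely many pairs, some cube is good for all of them and contributes at least $\delta K^{-2D}/2$ in absolute value. By saturation there is such a cube $Q$ which is good for every pair.

On $Q$, repeated use of \eqref{logder} gives (1). It then shows that $\log(|\phi|+N^{-A})$ varies by $o(1)$ on $Q$ for all large $A$, which gives (2).

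For (3), fix $\psi_1,\dots,\psi_s\in\mathcal D$, a number $A$ and a rational $\ep>0$. Consider the list of all vector functions $v_\beta=(\partial^\beta\psi_1,\dots,\partial^\beta\psi_s)$, together with the standard basis vectors multiplied by $N^{-A}$. By (1) and (2), the determinant of any $s$ vectors from this list has constant order of magnitude on $Q$, and the degrees of these determinants are bounded above. Choose $w_1,\dots,w_s$ from the list whose determinant has degree greater than the supremum minus $\ep$. By Cramer's rule, at each point of $Q$ each $v_\beta$ is a combination of the $w_i$ with coefficients bounded by $N^\ep$.

For a vector $b$ with $|b|\le N^A$ put $\psi_b=\sum b_i\psi_i$ and $M_b(z)=\max_i|b\cdot w_i(z)|$. Then $|\partial^\beta\psi_b(z)|\le sN^\ep M_b(z)$ for all $\beta$. So for every standard $j$, Taylor's formula gives
\begin{equation}\label{propagate}
|\psi_b(z')|\le N^{2\ep}(M_b(z)+1)\quad\text{for all }|b|\le N^A\text{ and }|z-z'|\le N^{-1/j}.
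\end{equation}
This is an internal condition on $j$. By saturation, one infinite $j$ works for all the countably many choices of $\psi_i,A,\ep$. Divide $Q$ into mildly many cubes of diameter at most $N^{-1/j}$, and let $R'$ be given by one of them on which $\la\Psi\ra$ is non-negligible. If $\psi_b$ is mild on a sub-box, then $M_b$ is mild there by Lemma~\ref{interp}. By \eqref{propagate}, $|\psi_b|\le N^{3\ep}$ on $R'$ for every $\ep>0$.
\end{proof}

\section{Polynomial arcs}\label{sec-arcs}

A function $\Phi$ on $[L]$ is \emph{uniform} if $L^{-1}\sum_{l\in P}\Phi(l)$ is negligible for every arithmetic progression $P\subseteq[L]$. Throughout this section $\Psi$ and $\Phi_h$ are bounded by $1$, and $h$ runs over a set of integer vectors, possibly empty.

\subsection{Freezing one polynomial}

\begin{lem}\label{select}
Let $L$ be a large integer and $p$ a real polynomial. Assume that $\Psi$ has non-negligible mean on $[L]$, and that $\Phi_h\,e(\theta p)$ is uniform on $[L]$ for all mild $h$ and all mild rationals $\theta$.

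Then there is $\kappa>0$ such that the following holds for every sufficiently small $\ep>0$, with $L'=\lfloor N^{\ep/2}\rfloor$. There is a polynomial $j\in\ZZ[l]$ of degree at most $2$, mapping the real interval $[0,L']$ into $[1,L]$, such that:
\begin{enumerate}
\item $\Psi\circ j$ has non-negligible mean on $[L']$, and $\Phi_h\circ j$ is uniform on $[L']$ for all mild $h$;
\item $p(j(l))=M(l)+\xi_0+\xi l+\omega(l)$, where $M$ is an integer-valued polynomial, $0\le\xi\le2N^{-\ep}$, and $\omega$ is a polynomial of degree at most $2\deg p$ whose coefficients are bounded by $N^{-\kappa}$;
\item if $e(tp)$ is uniform on $[L]$ for every mild integer $t\ne0$, then $\xi\ge N^{-\ep}$.
\end{enumerate}
\end{lem}

In (2) and below, the degree of a polynomial has its usual meaning.

\begin{proof}
We first multiply $\Psi$ by a cutoff function of $l/L$ with mild Lipschitz constant. This lets us assume that $\Psi$ vanishes within a non-negligible relative distance of the ends of $[L]$. The cutoff will be constant up to a negligible error on $j([L'])$, so it does not affect (1). Extend $\Psi$ and $\Phi_h$ by zero to all integers.

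\medskip\noindent\emph{Splitting $p$.}
Write $p=\sum\alpha_ix^i$. Let $s$ be the largest $i\ge1$ such that $\|t\alpha_i\|L^i$ is not mild for any mild integer $t\ge1$, and let $s=0$ if there is no such $i$. Then $p=p_0+p_1+p_2$, where $p_0=\sum_{i\le s}\alpha_ix^i$, the polynomial $qp_1$ has integer coefficients for some mild $q\ge1$, and the coefficient of $x^i$ in $p_2$ is a mild multiple of $L^{-i}$. If $s=0$ then $e(qp)$ is not uniform. So $s\ge1$ under the hypothesis of (3).

For a mild rational $\theta$, the function $e(\theta p_1)$ has mild period and $\theta p_2$ has mild variation on $[0,L]$. Hence $\Phi_he(\theta p_0)$ is uniform. By Lemma~\ref{overspill} there is $c>0$ with $L\ge N^c$ and
\begin{gather}
\Bigl|\sum_{x\in P}\Phi_h(x)e(\theta p_0(x))\Bigr|\le N^{-c}L,\label{test}\\
\|t\alpha_s\|\ge N^cL^{-s}\quad(1\le t\le N^c,\ s\ge1).\label{minor}
\end{gather}
Here \eqref{test} holds for all progressions $P$, whenever $h$ and the numerator and denominator of $\theta$ are at most $N^c$.

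\medskip\noindent\emph{Random arcs.}
Let $c_1>0$ be small in terms of $c$ and $s$. Put $\kappa_0=c_1/(30(s+1))$ and $H=\lfloor LN^{-\kappa_0}\rfloor$, and let $\ep$ be much smaller than $\kappa_0$. Consider
\[
j(X)=j_v(X)=v_0+q(v_1X+v_2X^2),
\]
where $v_0\in(-L,2L]$ and $v_1,v_2\in[H]$ are independent, uniformly distributed integers. The oscillation of $j/L$ on $[0,L']$ is negligible.

Let $\Delta^i\phi$ denote the $i$-th forward difference of $\phi$ at $0$, and let $V$ be the space of polynomials of degree at most $2s$. We consider functionals $\lambda=\sum_{i=1}^{2s}\lambda_i\Delta^i$ on $V$ with $\lambda_i\in\ZZ$ and $|\lambda_i|\le N^{c_1}$. For $l\ne l'$ in $[L']$, call $\lambda$ \emph{special} if it is a real linear combination of the evaluations at $l$ and $l'$. The zero functional is special.

\medskip\noindent\textbf{Claim.} \emph{If $\lambda$ is not special and $|\Theta|\le1$, then}
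\[
\EE_v\,\Theta(j(l),j(l'))\,e(\lambda(p_0\circ j))\ll N^{-c_1/2}.
\]

Put $Y=(X-l)(X-l')$ and $w=(qll',-l-l',1)$, so that $j_{v+tw}=j_v+tqY$. This shift does not change $j(l)$ or $j(l')$. For $t\in[H']$, where $H'=\lfloor HN^{-c_1}\rfloor$, it changes the distribution of $v$ by $O(N^{-c_1/2})$. We average over $t$ and apply the Cauchy--Schwarz inequality. It then suffices to show that
\begin{equation}\label{five}
\EE_v\,\EE_{t,t'\in[H']}\,e\bigl(\lambda(p_0\circ j_{v+tw})-\lambda(p_0\circ j_{v+t'w})\bigr)\ll N^{-c_1}.
\end{equation}

The phase is a polynomial of degree at most $s$ in five variables. Its homogeneous part of degree $s$ is $\alpha_sZ$, where
\[
Z=\lambda\bigl((j_v+tqY)^s-(j_v+t'qY)^s\bigr)
\]
has integer coefficients of size $N^{O_s(c_1)}$. The coefficient of $t$ in $Z|_{t'=0}$ is $sq\lambda(j_v^{s-1}Y)$. The $(s-1)$-th powers of the polynomials of degree at most $2$ span the polynomials of degree at most $2s-2$. So the products $j_v^{s-1}Y$ span the subspace of $V$ vanishing at $l$ and $l'$. Since $\lambda$ is not special, $Z\ne0$.

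Choose $u\in\{0,\dots,s\}^5$ with $Z(u)\ne0$. Up to an error $O(N^{-c_1})$, the left side of \eqref{five} is an average of means along progressions with step $u$ and length $\lfloor H'N^{-c_1}\rfloor\ge LN^{-3c_1}$. On each progression the phase has leading coefficient $\alpha_sZ(u)$. If one of the means exceeded $N^{-c_1}$, Weyl's inequality would give an integer $1\le t\le N^{O_s(c_1)}$ with $\|t\alpha_s\|\le N^{O_s(c_1)}L^{-s}$. For small $c_1$ this contradicts \eqref{minor}. The claim follows.

\medskip\noindent\emph{Conditioning.}
Let $W_1,\dots,W_{2s}$ be tent functions of height $1$ on $\RR/\ZZ$, with $W_1$ supported on $[N^{-\ep},2N^{-\ep}]$ and the others on $[0,N^{-\kappa_0}]$. Put
\[
W(v)=\prod_{i=1}^{2s}W_i(\Delta^i(p_0\circ j_v)).
\]
The Fourier coefficients of each $W_i$ have absolute sum $1$, and those with frequency above $N^{c_1}$ contribute $O(N^{\kappa_0-c_1})$. So $W$ is, up to $O(N^{-c_1/2})$, a combination of the functions $e(\lambda(p_0\circ j))$ whose coefficients have absolute sum at most $1$. The constant term is $\gg N^{-2s\kappa_0}$.

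Fix $l\in[L']$. Every $\lambda$ vanishes on the constants, and three distinct evaluations are linearly independent on $V$ when $s\ge1$. Hence a nonzero $\lambda$ is not special for a suitable $l'$. Let $\EE^W$ denote the average weighted by $W$. The claim, applied with $\Theta=1$ and with $\Theta=\Psi(j(l))$, gives
\begin{equation}\label{marginal}
\EE^W\Psi(j(l))=\tfrac13\,\EE_{x\in[L]}\Psi(x)+O(N^{-c_1/4}).
\end{equation}

Now fix $l\ne l'$. A special $\lambda$ has the form $\lambda(\phi)=\theta(\phi(l)-\phi(l'))$ with $\theta=\lambda_1/(l-l')$. When $j(l)$ and $v_2$ are fixed, $j(l')$ runs over a progression of length $H$. So by \eqref{test},
\[
\EE_v\,\Phi_h(j(l))\overline{\Phi_h(j(l'))}\,e(\lambda(p_0\circ j))\ll N^{\kappa_0-c}.
\]
Together with the claim, this gives $\EE^W\Phi_h(j(l))\overline{\Phi_h(j(l'))}\ll N^{-c_1/4}$ for $|h|\le N^c$. Consequently, for every $P\subseteq[L']$,
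\begin{equation}\label{second}
\EE^W\Bigl|\frac1{L'}\sum_{l\in P}\Phi_h(j(l))\Bigr|^2\ll\frac1{L'}.
\end{equation}

\medskip\noindent\emph{Choosing $j$.}
Let $\gamma>0$ be small. Apply Chebyshev's inequality to \eqref{second} for all $|h|\le L'^{\gamma}$, and for all progressions $P$ cut out by a residue class of modulus at most $L'^{\gamma}$ and an interval whose ends are multiples of $L'^{1-\gamma}$. There are $L'^{O(\gamma)}$ such pairs. So, outside an event of negligible weighted probability, all these normalized sums are at most $L'^{-1/4}$. Any other progression either has $O(L'^{1-\gamma})$ elements or differs from one of these in $O(L'^{1-\gamma})$ elements. Thus, outside that event, $\Phi_h\circ j$ is uniform for every mild $h$.

By \eqref{marginal}, the mean of $\Psi\circ j$ exceeds a fixed non-negligible number with non-negligible weighted probability. Hence some $j$ with $W>0$ satisfies (1). It meets the support of $\Psi$, so it maps $[0,L']$ into $[1,L]$.

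Finally, $p_0\circ j=\sum_i\Delta^i(p_0\circ j)\binom li$, and $W>0$ controls these differences modulo $1$. The polynomial $p_1\circ j-p_1(v_0)$ has integer coefficients. The non-constant coefficients of $p_2\circ j$ are mild multiples of $N^{-\kappa_0}$. This gives (2) and (3) with $\kappa=\kappa_0/2$.
\end{proof}

\subsection{Arcs in a tower}
A function $\phi$ on $[0,L]$ is \emph{flat} if there is $\kappa>0$ such that $|\phi^{(b)}|\le N^{-\kappa b}L^{-b}$ for all standard $b\ge1$. We record three properties.

\begin{enumerate}
\item[(F1)] A polynomial with negligible oscillation on $[0,L]$ is flat, by Markov's inequality.
\item[(F2)] If $\phi$ is flat with exponent $\kappa$ and $j:[0,L']\to[0,L]$ is a polynomial of degree at most $2$, then $\phi\circ j$ is flat with exponent $\kappa/3$. This follows from the chain rule, since $j'\ll L/L'$ and $j''\ll L/L'^2$.
\item[(F3)] Let $z:[0,L]\to B$ have flat coordinates and let $f$ be smooth on $B$. Then for every $A'$ we can write $f\circ z=p+\rho$, with $p$ a polynomial, $\rho$ flat and $|\rho|\le N^{-A'}$. Indeed $|(f\circ z)^{(b)}|\ll N^{A-\kappa b}L^{-b}$, so a Taylor polynomial of high degree will do.
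\end{enumerate}

An \emph{arc} in a tower $R$ is a polynomial map $\gamma:[0,L]\to R$, with $L$ a large integer, which takes integers to integer points and has flat box coordinates. Means along $\gamma$ are taken over $[L]$.

\begin{prop}\label{arcs}
Let $R$ be an equidistributed tower with $d=1$ and smooth steps. Suppose that $\la\Psi\ra_R$ is non-negligible and that $\Phi_h$ is uniform on $R$ for every mild $h$. Then there is an arc $\gamma$ in $R$ such that $\Psi\circ\gamma$ has non-negligible mean and $\Phi_h\circ\gamma$ is uniform for every mild $h$.
\end{prop}

\begin{proof}
Multiply $\Psi$ by a cutoff with mild Lipschitz constant, so that it vanishes within a non-negligible distance of the boundary of $B$. By equidistribution $\la\Psi\ra_R$ stays non-negligible, and the cutoff is constant up to a negligible error on any arc.

We view functions on $R(\ZZ)$ as functions of the base variable. For $i=0,\dots,k$ we construct an arc $\gamma_i$ in $R_i$ along which $\Psi$ has non-negligible mean, and along which
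\begin{equation}\label{twisted}
\Phi_h\,e(\theta_{i+1}f_{i+1}+\dots+\theta_kf_k)
\end{equation}
is uniform for all mild $h$ and all mild rationals $\theta_j$.

We have $e(\theta f_j)=e(\theta m_j)e(\theta y_j)$. The first factor has mild period and the second has mild Lipschitz constant. So the functions \eqref{twisted} with $i=0$ are uniform on $R$. By Lemma~\ref{overspill}, their sums over all progressions are bounded by $N^{-c}N_1$, with one $c$ for all mild data. Divide $R_0$ into intervals of length $\lfloor N^{-\ep}N_1\rfloor$, with $\ep$ small compared with $c$ and with $\st\log_NN_1$. One of them carries a non-negligible mean of $\Psi$, and we take it as $\gamma_0$.

Given $\gamma_i$, write $f_{i+1}\circ\gamma_i=p+\rho$ as in (F3), with $|\rho|\le N^{-1}$. Apply Lemma~\ref{select} to $p$ and the family \eqref{twisted} at level $i+1$, including the numerators and denominators of the $\theta_j$ in the index. We obtain $j$ and $M$, and the function
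\[
y=f_{i+1}\circ\gamma_i\circ j-M=\xi_0+\xi l+\omega+\rho\circ j
\]
is flat by (F1) and (F2). At some integer $l$ the value of $\Psi$ is nonzero. After adding an integer to $M$, the corresponding $y(l)$ lies in $J_{i+1}$ at a non-negligible distance from its ends. Hence $y$ maps $[0,L']$ into $J_{i+1}$, and we put $\gamma_{i+1}=(\gamma_i\circ j,M)$.
\end{proof}

We also need arcs which move mainly in the direction $\mathbf e$ of the last box coordinate.

\begin{prop}\label{vertical}
Let $R$ be a tower with $d=1$ and smooth steps, and let $\la\Psi\ra_R$ be non-negligible. If its height $k$ is positive, assume that $R$ and $R_{k-1}$ are equidistributed, and that $e(tf_k)$ is uniform on $R_{k-1}$ for every mild integer $t\neq0$.

Then there is $\kappa>0$ such that, for every sufficiently small $\ep>0$, there is an arc of length $\lfloor N^{\ep/2}\rfloor$ on which $\Psi$ has non-negligible mean and whose box coordinates have the form
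\[
z(l)=z_0+\xi l\,\mathbf e+\omega(l),\qquad N^{-\ep}\le\xi\le2N^{-\ep},\qquad|\omega^{(b)}|\le N^{-\kappa b}\quad(b\ge1).
\]
\end{prop}

\begin{proof}
If $k=0$, divide $R_0$, apart from a negligible proportion, into progressions of the required length with difference $\lceil N^{-\ep}N_1\rceil$.

If $k\ge1$, cut $\Psi$ off near the ends of $J_k$ and view it as a function on $R_{k-1}(\ZZ)$. Apply Proposition~\ref{arcs} to $R_{k-1}$ with the family $e(tf_k)$, $t\ne0$. Then carry out the last paragraph of its proof once more, with an empty family. Part (3) of Lemma~\ref{select} applies and gives the bounds for $\xi$. The bounds for $\omega$ follow from part (2) and from (F2), with an exponent that does not depend on $\ep$.
\end{proof}

\section{Weyl's criterion on towers}

\begin{thm}\label{weyl}
Let $R$ be a free tower.
\begin{enumerate}
\item[(E)] $R$ is equidistributed.
\item[(W)] If $f$ is moderate, definable and irrational on $R$, then $e(f)$ is uniform on $R$.
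\item[(L)] Let $d=1$, and let $g:R\to G$ be definable with moderate entries. Assume that $\chi\circ g$ is irrational for every mild horizontal character $\chi\ne0$. If $\Phi$ has integral $0$ on $G/\Gamma$ and mild Lipschitz norm, then $\Phi(g\Gamma)$ is uniform on $R$.
\end{enumerate}
\end{thm}

We first take $d=1$ and argue by induction on the height $k$. Assume all three statements, for all $G$, in heights less than $k$.

\subsection{Proof of (E)}
The case $k=0$ is clear. For $k\ge1$, the conditions $y_k\in J'$ and $m_k\equiv\rho\pmod q$ together say that $(f_k-\rho)/q$ lies in $J'/q$ modulo $1$. If one of the other sides of $B'$ is negligible, the assertion follows from (E) for $R_{k-1}$. Otherwise it follows from the Erd\H os--Tur\'an inequality, Lemma~\ref{overspill}, and (W) for the functions $tf_k/q$ on $R_{k-1}$, where $t\ne0$ is mild.

\subsection{Proof of (W)}
The indicator of a class is an average of characters, and these can be absorbed into $f$. So it is enough to derive a contradiction from the assumption that $\la e(f)\ra_R$ is non-negligible. Regularize for $f$ and the steps. Let $y$ be the last box coordinate, and put $a_r=\deg\partial_y^rf$. By Lemma~\ref{interp}, $a_0\ge a_1\ge\cdots$.

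\medskip\noindent\textbf{Case 1: $a_r>0$ for all $r$.}
Let $\kappa$ be given by Proposition~\ref{vertical} for $\Psi=e(f)$. The sequence $a_r$ converges, so for all large $r$,
\begin{equation}\label{slopes}
a_i-a_r<\tfrac\kappa2(r-i)\qquad(0\le i<r).
\end{equation}
(Treat $i\le r/2$ and $i>r/2$ separately.) Put $\ep=a_r/(r-\frac14)$, with $r$ so large that $\ep<\kappa/4$ and the proposition applies. Let $z(l)$ be the resulting arc, $L$ its length, and $\phi(l)=f(z(l))$.

By the chain rule, $\phi^{(r)}$ is $\xi^r\partial_y^rf$ plus finitely many other terms. Each of these is a constant times
\[
\xi^i\,(\partial^\beta\partial_y^if)\prod_j\omega^{(b_j)},\qquad i<r,\quad\sum_jb_j=r-i,
\]
where $\omega^{(b_j)}$ stands for one of its coordinates. By Lemma~\ref{interp} such a term has degree at most $a_i-i\ep-\kappa(r-i)$. By \eqref{slopes} this is less than $a_r-r\ep=-\ep/4$. So Proposition~\ref{regular}(2) gives $|\phi^{(r)}|=L^{-1/2+o(1)}$ on all of $[0,L]$. By Fact~\ref{vdc} the mean of $e(\phi)$ is negligible, a contradiction.

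\medskip\noindent\textbf{Case 2: some $a_r\le0$.}
Then $f$ differs by a mild smooth function from a polynomial in $y$.

If $k=0$, the mild function has a mild derivative, so it is almost constant on each piece of a subdivision into mildly many intervals. On one of these pieces $f$ is within a mild distance of a polynomial whose exponential sum is non-negligible. Fact~\ref{GT} for $G=\RR$ makes $f$ near-rational there, a contradiction.

Let $k\ge1$, and write $m=m_k=f_k-y$. Up to a mild function, $f$ is a polynomial in $m$ whose coefficients are moderate definable functions on $R_{k-1}$. Regularize $R_{k-1}$ for these coefficients, for $f_k$ and for its variables, using as weight the function $e(f)$ on $R(\ZZ)$. Let $\mathcal A$ be the ring of linear combinations of elements of $\mathcal D$ with moderate coefficients. Choose $r\ge0$ minimal such that
\[
f-\sum_{i\le r}b_im^i\quad\text{is near-rational on $R$, for some }b_i\in\mathcal A .
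\]

\noindent\textbf{Claim.} \emph{For all mild integers $(h_1,h_2)\ne(0,0)$, the function $h_1f_k+h_2b_r$ is irrational on $R_{k-1}$.}

\medskip
Suppose not. Then $h_2\ne0$, because $f_k$ is irrational. By Proposition~\ref{regular}(3), on the whole of $R_{k-1}$ we have $b_r=\theta f_k+P+\beta$, with $\theta$ a mild rational, $P$ a rational polynomial and $\beta\in\mathcal A$ mild. If $r=0$, then $b_0=\theta m+P+(\theta y+\beta)$, so $f$ is near-rational, which is false.

If $r\ge1$, then modulo polynomials in $m$ of degree less than $r$ over $\mathcal A$,
\[
b_rm^r\equiv\frac{\theta}{r+1}\bigl(m^{r+1}-(m-f_k)^{r+1}\bigr)+Pm^r+\beta(m-f_k)^r .
\]
Since $m-f_k=-y$, the right side is near-rational. This contradicts the minimality of $r$, and proves the claim.

\medskip
The exponential of a smooth near-rational function is almost constant on each piece of a partition into mildly many subtowers and classes. So, after passing to a subtower, there are a class $C$ on $R_{k-1}$ and a residue $\rho$ modulo a mild $q$ such that
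\[
\Bigl\la1_C\,1_{m\equiv\rho\ (q)}\,e\Bigl(\sum_{i\le r}b_im^i\Bigr)\Bigr\ra_R
\]
is non-negligible. Put $t=(f_k-\rho)/q$ and $Q(X)=\sum b_i(\rho+qX)^i$. By (E), we may replace the indicator of $J_k/q$ by a function $\psi$ supported in that interval and having mild Lipschitz norm. Then $\la1_C\,\Phi(t,Q)\ra_{R_{k-1}}$ is non-negligible, where
\[
\Phi(t,Q)=\sum_{X\in\ZZ}\psi(t-X)\,e(Q(X)).
\]

The pairs $(t,Q)$, with $t$ real and $Q$ a real polynomial of degree at most $r$, form a real unipotent group under
\[
(t,Q)(t',Q')=(t+t',\,Q(X-t')+Q'(X)).
\]
The pairs with $t\in\ZZ$ and $Q\in\ZZ[X]$ form a lattice, and $\Phi$ is right invariant under it. The central element $(0,\alpha)$ multiplies $\Phi$ by $e(\alpha)$, so $\Phi$ has integral $0$. Its Lipschitz norm is mild. The horizontal characters are the integer combinations of $t$ and the coefficient of $X^r$ in $Q$. In our situation this coefficient is $q^rb_r$. By the claim, (L) applies on $R_{k-1}$ and gives a contradiction.

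\subsection{Proof of (L)}
Suppose that $\la1_C\Phi(g\Gamma)\ra$ is non-negligible on a subtower. Regularize for $g$ and the steps. By (W), the functions $e(\chi\circ g)$ are uniform for mild $\chi\ne0$. Proposition~\ref{arcs} gives an arc $\gamma$ along which they remain uniform and $1_C\Phi(g\Gamma)$ has non-negligible mean.

Apply (F3) to the coordinates of $\log g$, with $A'$ large. We get a map $\tilde g$ with polynomial entries such that $g(\gamma(l))\tilde g(l)^{-1}$ is at a negligible distance from the identity. The function $1_C\circ\gamma$ has mild period. So $\Phi(\tilde g\Gamma)$ has non-negligible mean on some progression of mild difference and non-negligible density. By Fact~\ref{GT}, there is a mild $\chi\ne0$ such that $e(\chi\circ\tilde g)$ is almost constant on an initial part of this progression of non-negligible density. This contradicts the uniformity of $e(\chi\circ g\circ\gamma)$, and completes the induction for $d=1$.

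\subsection{Two base variables}
Let $d=2$ and $R_0=I\times I'$, with variables $u,v$. Put $K=\lceil3N_1\rceil$ and $w=u+Kv$. Choose integers $v_1<v_2$, as far apart as possible, with $[v_1-1,v_2]\subseteq I'$.

Form a tower $\tilde R$ with the single base variable $w\in[Kv_1,Kv_2)$. Its first step is $w/K$, with interval $I/K$ and variable $v$. The remaining steps are those of $R$. Apart from $O(1)$ values of $v$, the towers $R$ and $\tilde R$ have the same integer points. They have the same integer polynomials, and every subtower of $\tilde R$ contains a subtower of $R$.

The step $w/K$ is irrational. Otherwise $KN_2\|t/K\|$ would be mild for some mild integer $t\ge1$, which is impossible since $K$ and $N_2$ are large. Hence $\tilde R$ is free, and functions irrational on $R$ are irrational on $\tilde R$. This gives (W) for $d=2$, and (E) follows from it as before. \qed

\section{Normal towers}\label{sec-normal}

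In this section $d=1$, the base variable is $n$, and $R_0\subseteq(X,2X]$ with $X=N_1$.

\begin{defn}
A function $f$ is \emph{logarithmic} on $R$ if $f-t\log n$ is near-rational on $R$ for some moderate $t$. It is \emph{generic} if it is not logarithmic on any subtower.

Moderate numbers $t_1,\dots,t_p$ are \emph{independent} if $\sum h_it_i$ is not mild for any mild integer vector $h\ne0$.

A tower is \emph{normal} if its steps are $t_1\log n,\dots,t_p\log n$, with $t_1,\dots,t_p$ independent, followed by steps each of which is generic on the preceding tower. We denote the variables of the first $p$ steps by $\ell_1,\dots,\ell_p$.
\end{defn}

\begin{lem}\label{logs}
A tower with steps $t_1\log n,\dots,t_p\log n$ is free if and only if $t_1,\dots,t_p$ are independent. In particular, normal towers are free.
\end{lem}

\begin{proof}
Suppose that $\sum_{j\le i}h_jt_j$ is mild, with mild integers $h_j$ and $h_i\ne0$. Then $h_it_i\log n+\sum_{j<i}h_j\ell_j$ is mild, so the $i$-th step is near-rational.

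Conversely, let the $i$-th step be the first one that is not irrational. Say $qt_i\log n-P$ is mild on a subtower of $R_{i-1}$, with $P$ an integer polynomial and $q\ne0$ mild. By \eqref{dy} and Lemmas~\ref{interp} and~\ref{constant}, each $\partial P/\partial\ell_j$ is a mild constant $h_j$. Hence $\tau\log n$ is within a mild distance of a polynomial in $n$, where $\tau=qt_i-\sum_{j<i}h_jt_j$. Differentiating sufficiently many times in $x=n/X$, we find that $\tau$ is mild.
\end{proof}

A \emph{bracket function} is a function $n\mapsto F(m(n))$ given by a scheme with parameters in the ultrapower, whose functions $f_i$ are moderate everywhere.

\begin{prop}\label{normal}
Let $\nu$ be a mild function and $\phi$ a bracket function, and suppose that $X^{-1}\sum_{X<n\le2X}\nu(n)\phi(n)$ is non-negligible. Then $\la\nu1_C\ra_R$ is non-negligible for some normal tower $R$ with smooth steps and some class $C$. Given independent $t_1,\dots,t_{p_0}$, we may require that $R$ begins with the steps $t_1\log n,\dots,t_{p_0}\log n$.
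\end{prop}

\begin{proof}
By a \emph{presentation} of size $(k,p)$ we mean the following data:
\begin{itemize}
\item steps $t_1\log n,\dots,t_p\log n$, with arbitrary moderate $t_i$ beginning with the prescribed ones;
\item $k$ further steps, definable and moderate everywhere;
\item a class $C$ and a definable $F$ with $|F|\le1$.
\end{itemize}
We require that $X^{-1}\sum\nu(n)F(m(n))1_C(m(n))$ be non-negligible, where $m(n)$ is the vector of successive integer parts. Presentations exist by hypothesis. Choose one whose size is lexicographically minimal.

We go through its steps in order. We maintain a normal tower $R$ formed from the steps already treated, such that the sum restricted to the $n$ lying under $R(\ZZ)$ is non-negligible. Let $f$ be the next step. Regularize $R$ for $f$, $\log n$ and the variables.

If $f$ is one of the first $p$ steps and is irrational on $R$, or is one of the last $k$ steps and is generic on $R$, we adjoin it with the interval $[0,1)$. By Lemma~\ref{logs} the tower remains normal, and the prescribed steps are all adjoined.

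We claim that there is no other case. Otherwise Proposition~\ref{regular}(3) shows that $f-t\log n-P/q$ is mild on all of $R$, for an integer polynomial $P$ and a mild $q\ge1$. Here $t=0$ if $f$ is one of the first $p$ steps. Put $\ell=\lfloor t\log n\rfloor$. The integer $b=q\lfloor f\rfloor-q\ell-P$ is mild. Let $q'$ be the modulus of $C$. By the pigeonhole principle we may fix $b$, and also the residues modulo $qq'$ of $\ell$ and of all variables other than $\lfloor f\rfloor$. Then $\lfloor f\rfloor$ equals
\[
\eta=\ell+(P+b)/q ,
\]
and its residue modulo $q'$ is fixed. On the chosen residue class $\eta$ is an integer, so the condition that $b$ has the chosen value is the definable condition $0\le f-\eta<1$.

Now delete the step $f$. Substitute $\eta$ for its variable in the later steps and in $F$. Multiply $F$ by the indicators of the last condition and of $R$. If $t\ne0$, insert $t\log n$ after the first $p$ steps. The result is a presentation of size $(k,p-1)$, $(k-1,p)$ or $(k-1,p+1)$, contrary to minimality.

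So all steps are adjoined. Finally, regularize for $F$ and the steps. Then $F$ has mild derivatives, and after a subdivision into mildly many subtowers we may replace it by a constant.
\end{proof}

\begin{cor}\label{dichotomy}
Under the assumptions of Proposition~\ref{normal}, one of the following holds.
\begin{enumerate}
\item $X^{-1}\sum_{n\in P}\nu(n)n^{i\tau}$ is non-negligible for some progression $P\subseteq(X,2X]$ and some moderate $\tau$.
\item $\la\nu\,1_C\,e(f)\ra_R$ is non-negligible for some normal tower $R$, some class $C$, and some moderate definable $f$ which is generic on $R$.
\end{enumerate}
\end{cor}

\begin{proof}
Take $R$ and $C$ as in the proposition, with as few generic steps as possible. Let $f'$ be the last step, if there is one. The conditions imposed on its variable by $R$ and $C$ say that $f'/q$ lies in an interval modulo $1$, where $q$ is the modulus of $C$. By (E) we may replace the indicator of this interval by a function with mild Lipschitz norm, and then by a trigonometric polynomial of mild degree with bounded coefficients. So for some mild $h$, the function $\nu\,e(hf'/q)$ has a non-negligible sum over a class in the preceding tower.

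If $f'$ is generic, then $h\ne0$ by minimality, and (2) holds. If there are no generic steps, we repeat this expansion for each of the steps $t_i\log n$ and arrive at (1).
\end{proof}

\section{Bilinear sums}\label{sec-bilinear}

\begin{thm}\label{bilinear}
Let $R$ be a normal tower with $R_0\subseteq(X,2X]$, let $C$ be a class, and let $f$ be moderate, definable and generic on $R$. View $\Psi=1_Ce(f)$ as a function of $n$, equal to zero off the integers lying under $R(\ZZ)$. If $U,V$ are large and $a,b$ are mild functions, then
\[
\frac1{UV}\sum_{U<u\le2U}\ \sum_{V<v\le2V}a(u)b(v)\Psi(uv)
\]
is negligible.
\end{thm}

Assume the contrary. Then $UV\asymp X$. The Dirichlet convolution of $a$ and $b$ is mild, so after regularizing we may assume that $f$ and the steps of $R$ are smooth. Let these steps be $t_1\log n,\dots,t_p\log n,f_1,\dots,f_k$, with variables $\ell=(\ell_1,\dots,\ell_p)$ and $m_1,\dots,m_k$. Let $R^{(i)}$ be the truncation of $R$ after $f_i$, so that $R^{(0)}$ consists of the logarithmic steps.

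\subsection{The product tower}
Apply the Cauchy--Schwarz inequality in each of the two variables, and then fix the two new variables. We get $u',v'$ such that
\[
\EE_{u,v}\,\Psi(uv)\overline{\Psi(uv')}\,\overline{\Psi(u'v)}
\]
is non-negligible. The last two factors are bracket functions of $u$ and of $v$. We apply Proposition~\ref{normal} first in $u$ and then in $v$, prescribing $t_1,\dots,t_p$ both times. This gives normal towers $S$ over $u$ and $T$ over $v$, with smooth steps, such that $\Psi(uv)$ has a non-negligible sum over some class in $\Pi_0=S\times T$. We write $\lambda$ and $\lambda'$ for the variables of the first $p$ steps of $S$ and of $T$.

The product $\Pi_0$ is a tower with $d=2$, and it is free. Indeed, if a step of one factor were near-rational on a subtower, we could fix the variables of the other factor at an integer point and contradict the freeness of the first.

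We have $\lfloor t_j\log uv\rfloor=\lambda_j+\lambda'_j+\epsilon_j$ with $\epsilon_j\in\{0,1\}$. By the pigeonhole principle we fix $\epsilon$. We then regularize $\Pi_0$ for the indicator of the condition $(uv,\lambda+\lambda'+\epsilon)\in R^{(0)}$. After this the condition holds on all of $\Pi_0$, and we have a map
\[
\pi:\Pi_0\to R^{(0)},\qquad n=uv,\quad\ell=\lambda+\lambda'+\epsilon .
\]
Let $\Pi_i$ be obtained from $\Pi_0$ by adjoining the pullbacks of $f_1,\dots,f_i$, with the same intervals and the same variables $m_1,\dots,m_i$. The map extends to $\pi:\Pi_i\to R^{(i)}$.

In box coordinates $\pi$ has a simple form. The base coordinate $x$ of $R$ is a constant multiple of $x_ux_v$. The $j$-th logarithmic coordinate is $y_j=y_j^S+y_j^T-\epsilon_j$. The coordinates of the generic steps are unchanged. So smooth functions pull back to smooth functions, and the image of a subtower contains a subtower.

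By construction, $e(f\circ\pi)$ is not uniform on $\Pi_k$. We shall show that $\Pi_k$ is free and that $f\circ\pi$ is irrational on it. This contradicts Theorem~\ref{weyl}.

\subsection{Separating the variables}
Let $\Pi'$ be a subtower of $\Pi_i$. A smooth function on $\Pi'$ is \emph{split} if it is the sum of a smooth function on the $S$-factor, a smooth function on the $T$-factor, and a mild function. A polynomial is \emph{separated} if it is the sum of a polynomial in the variables of $S$ and a polynomial in the variables of $T$.

\begin{lem}\label{separate}
The following hold for $i=0,\dots,k$ and every subtower $\Pi'$ of $\Pi_i$.
\begin{enumerate}
\item[(a)] $\Pi_i$ is free.
\item[(b)] An integer polynomial which is split on $\Pi'$ is separated. If it is within a mild distance of a smooth function on one factor, then it involves only the variables of that factor.
\item[(c)] Let $F$ be smooth on $R^{(i)}$ and let $P$ be an integer polynomial. If $P-F\circ\pi$ is split on $\Pi'$, then $F$ is logarithmic on some subtower of $R^{(i)}$.
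\end{enumerate}
\end{lem}

Part (c) for $i=k$ shows that $f\circ\pi$ is irrational, because $f$ is generic. So the lemma completes the proof of Theorem~\ref{bilinear}.

\begin{proof}
We use induction on $i$. Part (a) is known for $i=0$. For $i>0$ it follows from (c) for $i-1$, because $f_i$ is generic.

\medskip
(b) Let $P$ be split. Suppose that it involves some $m_j$, and take $j$ maximal. Differentiate in the box coordinate of $m_j$. By \eqref{dy} and Lemma~\ref{interp}, $\partial P/\partial m_j$ is mild. By Lemma~\ref{constant} it is a nonzero mild constant $h$. Thus $P=hm_j+P'$, where $P'$ does not involve $m_j,\dots,m_i$. It follows that $P'+hf_j\circ\pi$ is split on a subtower of $\Pi_{j-1}$. By (c) for $j-1$, this contradicts the genericity of $f_j$.

So $P=P(\sigma,\tau)$, where $\sigma$ and $\tau$ are the variables of $S$ and $T$. By (E) we can choose integer points $\sigma_0,\tau_0$ in the two factors of $\Pi'$. The integer polynomial
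\[
P(\sigma,\tau)-P(\sigma_0,\tau)-P(\sigma,\tau_0)+P(\sigma_0,\tau_0)
\]
is mild and vanishes at a point. By Lemma~\ref{constant} it is zero. For the second assertion, argue in the same way with $P(\sigma,\tau)-P(\sigma,\tau_0)$ or $P(\sigma,\tau)-P(\sigma_0,\tau)$.

\medskip
(c) We are free to subtract a separated polynomial from $P$. We are also free to subtract a polynomial in $n,\ell,m$ with rational coefficients of mild common denominator from $F$, and its pullback from $P$. We reduce $P$ to zero by these operations.

\medskip\noindent\emph{Step 1: the other variables of $S$ and $T$.}
Suppose that $P$ involves a variable of $S$ other than $u$ and $\lambda$, and let $w$ be the last one. The map $\pi$ does not depend on the box coordinate of $w$. Differentiating in that coordinate, we see that $\partial P/\partial w$ is within a mild distance of a smooth function on the $S$-factor. By (b), every monomial of $P$ containing $w$ involves only variables of $S$, and we delete these monomials. Repeating this for $S$ and for $T$, we may assume that $P\in\ZZ[u,v,\lambda,\lambda',m]$.

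\medskip\noindent\emph{Step 2: invariance.}
Consider the vector fields on $\Pi'$ and on $R^{(i)}$ given in box coordinates by
\begin{gather*}
X_0=x_u\partial_{x_u},\qquad Y_0=x_v\partial_{x_v},\qquad Z_0=x\partial_x,\\
X_j=-\partial_{y_j^S},\qquad Y_j=-\partial_{y_j^T},\qquad Z_j=-\partial_{y_j}\qquad(1\le j\le p).
\end{gather*}
For $0\le j\le p$ we have $X_j(F\circ\pi)=Y_j(F\circ\pi)=(Z_jF)\circ\pi$. Thus $X_j-Y_j$ annihilates every function pulled back by $\pi$, including the $m$'s. It also preserves split functions. Hence $(X_j-Y_j)P$ is split.

Introduce the formal operators
\[
D_j=\frac{\partial}{\partial\lambda_j}-\frac{\partial}{\partial\lambda'_j},\qquad E=u\frac{\partial}{\partial u}-v\frac{\partial}{\partial v}.
\]
On $P$, the field $X_j-Y_j$ acts as $D_j$ for $j\ge1$, and $X_0-Y_0$ acts as $E+\sum t_jD_j$. By (b), each $D_jP$ is separated. Therefore $EP$ is split, and by (b) it is separated too.

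The operator $E$ multiplies a monomial by its degree in $u$ minus its degree in $v$. So the monomials of $P$ in which these degrees differ are separated, and we delete them. Now
\[
P=\sum_\omega\omega\cdot P_\omega(\lambda,\lambda'),
\]
where $\omega$ runs over the monomials in $uv,m_1,\dots,m_i$. For $\omega\ne1$, no monomial of $\omega D_jP_\omega$ is separated. Hence $D_jP_\omega=0$ for all $j$, and $P_\omega$ is an integer polynomial in $\lambda+\lambda'$. These terms are pullbacks of integer polynomials in $n,\ell,m$, and we remove them. We are left with $P=P(\lambda,\lambda')$.

\medskip\noindent\emph{Step 3: the logarithmic variables.}
Put $H_{ab}=\partial^2P/\partial\lambda_a\partial\lambda'_b$ for $1\le a,b\le p$. Since $D_jP$ is separated, $D_jH_{ab}=0$. So $H_{ab}$ is a polynomial in $\lambda+\lambda'$.

The operators $X_aY_b$ send split functions to mild ones, and the $Z_a$ commute. So $(X_aY_b-X_bY_a)P$ is mild for $0\le a,b\le p$. For $a,b\ge1$ this function is $H_{ab}-H_{ba}$, which is therefore a mild integer constant by Lemma~\ref{constant}. For $a=0$ and $b\ge1$ it is $\sum_jt_j(H_{jb}-H_{bj})$. The $t_j$ are independent, so $H_{ab}=H_{ba}$.

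Moreover, $\partial H_{ab}/\partial\lambda_c$ is symmetric in $a$ and $c$. By the Poincar\'e lemma, $(H_{ab})$ is the Hessian of a polynomial $Q$ evaluated at $\lambda+\lambda'$, and the coefficients of $Q$ are rational with a standard common denominator. The difference $P-Q(\lambda+\lambda')$ is separated. We may thus assume that $P=0$, so that $F\circ\pi$ is split.

\medskip\noindent\emph{Step 4: conclusion.}
Apply $X_aY_b$ to $F\circ\pi$, and also differentiate it in the coordinates of the generic steps. On a subtower of $R^{(i)}$ we find that all $Z_aZ_bF$ are mild, as are the first derivatives of $F$ in those coordinates. Taylor's formula in $\log x,y_1,\dots,y_p$ then shows that, up to a mild function,
\[
F=c_0+\tau\log n+\sum_{j\le p}c_jy_j ,
\]
with moderate coefficients. Rounding the $c_j$ to integers changes the right side by a mild function. Since $y_j=t_j\log n-\ell_j$, the function $F$ is logarithmic on this subtower.
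\end{proof}

\section{The main theorem}

We now return to the standard statements of the introduction.

\begin{proof}[Proof of Theorem~\ref{inverse}]
Suppose that the theorem fails. For each $j$ choose a counterexample with $c=1/j$, $A'=j$ and $N\ge j$, and pass to the ultrapower. Replace each $f_i$ by $0$ wherever $|f_i|>N^A+1$; by admissibility this does not change the sequence. We obtain an infinite $N$ and a bracket function $\phi$ such that $N^{-1}\sum_{n\le N}\mu(n)\phi(n)$ is non-negligible. On the other hand, $|\sum_{n\in P}\mu(n)n^{i\tau}|<N^{1-\ep}$ for all progressions $P\subseteq[N]$ and all moderate $\tau$.

By dyadic decomposition we may restrict the first sum to an interval $(X,2X]$ with $N/X$ mild. Apply Corollary~\ref{dichotomy} with $\nu=\mu$. Its first alternative is excluded. So $X^{-1}\sum\mu(n)\Psi(n)$ is non-negligible for some $\Psi$ as in Theorem~\ref{bilinear}.

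Put $W=X^{1/3}$. For $n>W$, Vaughan's identity \cite[\S13.4]{IK} reads
\[
\mu(n)=-\sum_{b,c\le W,\ bc\mid n}\mu(b)\mu(c)+\sum_{b,c>W,\ bc\mid n}\mu(b)\mu(c).
\]
It expresses our sum as
\[
\sum_{u\le W^2}a(u)\sum_v\Psi(uv)+\sum_{u,v>W}\mu(u)b(v)\Psi(uv),
\]
where $a$ and $b$ are bounded by the divisor function, and so are mild. Split the range of $u$ into mildly many dyadic intervals $(U,2U]$. If $U$ is mild, the piece belongs to the first sum. Each inner sum is then a negligible multiple of $X$ by Theorem~\ref{weyl}(W), since $f$ is irrational. In every other nonzero piece both $U$ and $X/U$ are large. Splitting the range of $v$ dyadically, we can apply Theorem~\ref{bilinear}. So the whole sum is a negligible multiple of $X$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Apply Theorem~\ref{inverse} with $\ep=1/10$. For large $N$ its conclusion contradicts \eqref{mobius-major}, since we may take the modulus of $P$ to be at most $N$.
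\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-nil}]
Mal'cev coordinates adapted to $\Gamma$ identify $G$ with $\RR^D$, with a polynomial group law, in such a way that $[0,1)^D$ is a fundamental domain \cite[Chapter 5]{CG}. The representative of $g\Gamma$ in this domain is computed by $D$ successive integer parts of polynomials, all of size $N^{O(1)}$. So the indicator of the event that it lies in a given cube is given by one scheme, with the cube as a parameter.

Let $c$ be the exponent of Theorem~\ref{main} for that scheme. Divide $[0,1)^D$ into cubes of side about $N^{-c/(D+1)}$, and replace $\Phi$ by a constant on each. The total error is $O(N^{1-c/(D+1)})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-primes}]
We have $\Lambda(n)=-\sum_{d\mid n}\mu(d)\log d$. So the error term is
\[
-\sum_{r\le N^{1-\eta}}\ \sum_{N^\eta<d\le N/r}\mu(d)\log d\;F_a[rd].
\]
The sequences $d\mapsto F_a[rd]$ come from one scheme with parameter $(a,r)$. This parameter is $(A',M)$-admissible for all $N^\eta\le M\le N/r$, where $A'=\max(A,1)/\eta$. By Theorem~\ref{main} and partial summation, the inner sum is $O((N/r)^{1-c}\log N)$ for some $0<c<1$. Summing over $r$ gives $O(N^{1-c\eta}\log N)$. For sequences on nilmanifolds use Corollary~\ref{cor-nil} in place of Theorem~\ref{main}.
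\end{proof}

\section{On uniform distribution}

In this section $f_1,\dots,f_k$ are fixed definable functions, with no varying parameter. Put $R_0(N)=[1,N]$ and
\[
R_i(N)=\{(m,m_i):m\in R_{i-1}(N),\ 0\le f_i(m)-m_i<1\}.
\]
A \emph{cell of width $\delta$} in $R_i(N)$ is the subset on which $m_0/N$ and the $f_j-m_j$ are confined to given subintervals of $[0,1]$ of length $\delta$.

\begin{defn}
A definable map $\phi:\RR^{i+1}\to\RR^r$ is \emph{strongly irrational} over $f_1,\dots,f_i$ if it is bounded by $N^{O(1)}$ on $R_i(N)$, and for every $D$ there is $\ep>0$ with the following property. For all large $N$, every $h\in\ZZ^r$ with $0<|h|\le N^\ep$, and every $P\in\ZZ[m_0,\dots,m_i]$ of degree at most $D$, the function $|h\cdot\phi-P|$ exceeds $N^\ep$ somewhere in each cell of width $N^{-\ep}$.
\end{defn}

\begin{thm}\label{equi}
Assume that each $f_i$ is strongly irrational over $f_1,\dots,f_{i-1}$. Let $g:\RR^{k+1}\to G$ be definable, with entries bounded by $N^{O(1)}$ on $R_k(N)$. Let $\chi_1,\dots,\chi_r$ be a basis of the horizontal characters, and assume that $(\chi_1\circ g,\dots,\chi_r\circ g)$ is strongly irrational over $f_1,\dots,f_k$. Then for every Lipschitz function $\Phi$ on $G/\Gamma$ there is $c>0$ such that
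\begin{align}
\frac1N\sum_{n\le N}\Phi(g(m(n))\Gamma)&=\int_{G/\Gamma}\Phi+O(N^{-c}),\label{eq-int}\\
\frac1N\sum_{n\le N}\Lambda(n)\Phi(g(m(n))\Gamma)&=\int_{G/\Gamma}\Phi+O(N^{-c}).\label{eq-prime}
\end{align}
\end{thm}

\begin{proof}
For constant $\Phi$ the first formula is trivial, and the second is the prime number theorem with the error term that follows from Fact~\ref{qrh}. So assume that $\int\Phi=0$. It suffices to show that both averages are negligible for every infinite $N$.

For such $N$, the set $R_k(N)$ is a tower. Every subtower contains a cell of width $N^{-\ep}$ for each standard $\ep>0$. Hence the hypotheses say that this tower is free, and that $\chi\circ g$ is irrational for every mild $\chi\neq0$. By Theorem~\ref{weyl}(L), the function $\Phi(g\Gamma)$ is uniform on it. This gives \eqref{eq-int}, without the use of Fact~\ref{qrh}.

By Lemma~\ref{overspill} there is also $c_0>0$ such that
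\[
\Bigl|\sum_{n\le N,\ d\mid n}\Phi(g(m(n))\Gamma)\Bigr|\le N^{1-c_0}\qquad(d\le N^{c_0}).
\]
Corollary~\ref{cor-primes} with $\eta=c_0/2$ now gives \eqref{eq-prime}.
\end{proof}

\begin{sample}
Work in $\RR_{\exp}$, with $G=\RR$ and $\Gamma=\ZZ$. Take
\[
f_1=\sqrt2\,m_0^2,\qquad g=m_0^\pi\sqrt y,\qquad\text{where }y=\sqrt2\,m_0^2-m_1 .
\]
Suppose that $|hf_1-P|\le N^\ep$ on a cell of width $N^{-\ep}$, with $\ep$ small. Then $P$ has degree at most $2$ and $\|h\sqrt2\|\ll N^{-2+3\ep}$. This is impossible for $0<|h|\le N^\ep$, so $f_1$ is strongly irrational.

To treat $g$, fix a value $m_0\ge N^{1-\ep}/2$ in the cell, and take a difference of order $D+1$ in $y$ with step comparable to $N^{-\ep}$. It annihilates every $P$ of degree at most $D$, and on $hg$ it has size $\gg N^{\pi-O_D(\ep)}$. So $g$ is strongly irrational over $f_1$.

By Theorem~\ref{equi}, the sequence $n^\pi\sqrt{\{\sqrt2\,n^2\}}$ is uniformly distributed modulo $1$, along the integers and along the primes.
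\end{sample}

\end{document}
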